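\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\supp{\operatorname{supp}}
\def\eps{\varepsilon}
\def\vt{\vartheta}
\def\ov{\overline}
\def\p{\partial}
\def\db{\overline\partial}
\def\ts{\tilde\sigma}
\def\tw{\tilde w}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Irregularity on H\"older domains]{Failure of global regularity\\ on worm-like domains with H\"older boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kohn's global regularity theorem for the $\db$-equation fails on pseudoconvex domains with H\"older boundary.

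For every $p>2$ we construct such a domain in $\bbC^4$, and a closed $(0,1)$-form, smooth up to the boundary, which has no primitive in $L^p$. Near each boundary point the form has a smooth primitive. On the same domain, no bounded projection of $L^2$ onto the Bergman space maps all smooth functions into $L^p$.

If the dimension and the finite exponent $p$ are allowed to grow, the H\"older exponent of the boundary can be any number less than $1$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $0<\alpha<1$. A bounded domain $\Omega\subset\bbC^n$ has \emph{$C^\alpha$ boundary} if near each boundary point, in suitable orthonormal real coordinates, it is the region above the graph of a function that is H\"older continuous of exponent $\alpha$. We write $C^\infty(\ov\Omega)$ and $W^s(\Omega)$ for the spaces of restrictions to $\Omega$ of smooth functions and of Sobolev functions on $\bbC^n$, and $A^2(\Omega)$ for the Bergman space. We are concerned with the equation $\db u=f$, and with projections onto holomorphic functions, on pseudoconvex domains of this class.

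On the smooth worm domain of Diederich and Forn\ae ss \cite{DF}, the Bergman projection preserves neither $W^s$ for large $s$ \cite{Barrett} nor $C^\infty(\ov\Omega)$ \cite{Christ}. The cause is the winding of the non-smooth model
$$
D_\beta=\Big\{(z_1,z_2)\in\bbC^2:\ \Re\big(z_1e^{-i\log|z_2|^2}\big)>0,\ \big|\log|z_2|^2\big|<\beta-\tfrac\pi2\Big\}.
$$
Monguzzi and Peloso \cite{MP} set out to carry this analysis over to the Szeg\"o projection and the complex Green operator. As a first step they proved that the Szeg\"o projection of a Lipschitz domain biholomorphic to $D_\beta$ is regular in all Lebesgue--Sobolev spaces with $1<p<\infty$. See also \cite{LS}, and see \cite{BEP} for the search for regular non-orthogonal projections on $D_\beta$.

Behind these works is the question of how much regularity the winding can destroy. On a smooth domain it only spoils particular operators. Indeed, Kohn \cite{Kohn} proved that on every smooth bounded pseudoconvex domain a closed form with coefficients in $C^\infty(\ov\Omega)$ has a primitive in $C^\infty(\ov\Omega)$, and that for each $s\ge0$ a suitably weighted Bergman projection preserves $W^s$. We show that on a H\"older domain the winding can spoil all solutions and all projections at once.

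\medskip
Our results hold in each of the following two situations.
\begin{itemize}
\item[{\bf (I)}] The exponent $p\in(2,\infty)$ is arbitrary, $n=4$, and $\alpha>0$ is small enough.
\item[{\bf (II)}] The exponent $\alpha\in(0,1)$ is arbitrary, and $n$ and $p<\infty$ are suitably chosen in terms of $\alpha$.
\end{itemize}

\begin{theorem}\label{main1}
In both cases there exist a bounded pseudoconvex domain $\Omega\subset\bbC^n$ with $C^\alpha$ boundary, and a $\db$-closed $(0,1)$-form $f$ with coefficients in $C^\infty(\ov\Omega)$, such that
$$
\db u=f
$$
has no solution $u\in L^p(\Omega)$. The form $f$ lies in the closure of $\db\,C^\infty(\ov\Omega)$.
\end{theorem}

\begin{theorem}\label{main2}
Let $\Omega$ be the domain constructed for Theorem \ref{main1}. For every bounded projection $P$ of $L^2(\Omega)$ onto $A^2(\Omega)$, orthogonal or not, there exists $g\in C^\infty(\ov\Omega)$ such that $Pg\notin L^p(\Omega)$.
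\end{theorem}

\begin{corollary}\label{main3}
{\bf (1)} For every $s>0$ there is a bounded pseudoconvex domain in $\bbC^4$ with H\"older boundary for which both theorems hold with $W^s$ in place of $L^p$.

{\bf (2)} There are a pseudoconvex domain $\Omega\subset\bbC^4$ with H\"older boundary and a ball $B\supset\ov\Omega$ such that the maximal operator $\db:L^2_{0,2}(B\setminus\ov\Omega)\to L^2_{0,3}(B\setminus\ov\Omega)$ does not have closed range.
\end{corollary}

In particular, $f$ has no bounded primitive. By H\"ormander's theorem \cite{Hor} it has one in $L^2$, so (I) says that in the class of H\"older domains the exponent $2$ cannot be improved, even for smooth data. By (II), Kohn's theorem extends to no class $C^\alpha$ with $\alpha<1$. The obstruction is global: on a pseudoconvex H\"older domain, smooth closed forms always have smooth primitives near each boundary point (see Subsection \ref{local}).

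\medskip
Kohn's theorem has been extended to compact sets with good Stein neighborhood bases by Dufresnoy \cite{Duf}, and to piecewise smooth domains by Michel and Shaw \cite{MS}. Harrington \cite{Har} obtained Sobolev estimates under finite smoothness of the boundary. Shaw \cite[Problem 3]{Shaw} asks for $W^1$ estimates on Lipschitz pseudoconvex domains, and Fu, Laurent-Thi\'ebaut and Shaw \cite[Remark 5.10]{FLS} raise the related problem of closed range on annuli with a Lipschitz hole. Corollary \ref{main3} shows that in neither problem can ``Lipschitz'' be replaced by ``H\"older''. This contrasts with hyperconvexity, which Chen \cite{Chen} showed to persist for H\"older boundaries.

Smooth solvability is known to fail on the Hartogs triangle \cite{CC}, whose boundary is not a graph near the origin. Sibony \cite{Sib2} and Forn\ae ss and Sibony \cite{FS} found smooth domains on which $L^\infty$ estimates, or $L^p$ estimates with $p>2$, fail. By Kohn's theorem their data cannot be smooth up to the boundary. We know of no earlier counterexample with smooth data on a domain whose boundary is locally a graph.

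Our domain contains holomorphic curves which go many times around an annulus, at a distance from the boundary that decreases doubly exponentially with the number of turns. This is compatible with a H\"older boundary because the direction in which the boundary is a graph changes along the annulus. The boundary is built from the functions $\omega^{-iS}$, whose argument $-S\log|\omega|$ is the winding of the worm. Far along each curve we insert Hartogs fibers whose radius peaks at the zeros of a polynomial. This device, and the way it separates $p=2$ from $p>2$, come from \cite{Sib1,FS}. The idea that going around a loop can multiply an order of growth comes from the counterexamples to Serre's problem in \cite{Skoda,CL}. The new ingredient is the nested system of sectors \eqref{tooth}.

We do not treat the Szeg\"o projection itself. We also do not know whether there are examples with $n<4$, or whether $n$ can be taken independent of $\alpha$ in (II).

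\medskip
The paper is organized as follows. In Section \ref{sec2} we construct $\Omega$ and prove that it is pseudoconvex with $C^\alpha$ boundary. In Section \ref{sec3} we prove an inequality for holomorphic functions in $L^p$ which some almost holomorphic functions violate. Section \ref{sec4} contains the proofs of the main results and of two lemmas.

\section{The domain and its boundary}\label{sec2}

\subsection{Multipliers on a strip}
Throughout, $\omega\in\bbC\setminus\{0\}$ and $\zeta=x+iy$ is a determination of $-i\log\omega$. Thus $\omega=e^{i\zeta}$ and $y=-\log|\omega|$. For a positive integer $\nu$ we set $R_\nu=\{\zeta:|x|\le\nu,\ |y|\le2\}$.

Let $\Theta>1$, and let $Q_1,\dots,Q_N$ be compact subsets of $\{|\log|\omega||\le2\}$ whose interiors cover $\{|\log|\omega||\le1\}$. We call this cover \emph{$\Theta$-admissible} if the following holds. Given $\nu$, $c\in(0,2\pi]$ and $\vt>0$, for all large $\Lambda$ there are entire functions $\xi_1,\dots,\xi_N$ such that, with $\phi(x)=\Lambda e^{c(x+\nu)}$,
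\begin{align}
&|\xi_j(\zeta)|+|\xi_j'(\zeta)|\le\Lambda^{-1}e^{\Theta\phi(x)}&&\text{if }\zeta\in R_\nu,\label{xi1}\\
&|\arg\xi_j(\zeta)|\le\vt,\quad|\xi_j(\zeta)|\ge e^{\phi(x)/\Theta}&&\text{if }\zeta\in R_\nu,\ e^{i\zeta}\in Q_j.\label{xi2}
\end{align}
The next lemma is proved in Section \ref{sec4}.

\begin{lem}\label{cover}
{\bf (1)} For some $\Theta>1$ there is a $\Theta$-admissible cover with $N=2$.

{\bf (2)} For every $\Theta>1$ there is a $\Theta$-admissible cover.
\end{lem}

We put $\lambda=1/\alpha$, $a=\max\big(\frac12,\sqrt{2/p}\big)<1$ and $n=N+2$. From now on we fix a $\Theta$-admissible cover such that
\begin{equation}\label{param}
\lambda>\Theta^3,\qquad p(1-a)^2\lambda\ge10^4N\Theta^2 .
\end{equation}
In case (I) we use part (1) of the lemma and take $\lambda$ large. In case (II) we take $\Theta^3<\lambda$, use part (2), and then take $p$ large.

\subsection{Construction of the domain}
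We write the points of $\bbC^n$ as $(\omega,w,z)$ with $w\in\bbC^N$, and set $\sigma=w_1+\dots+w_N$. Let $\nu_0\ge20$ be a large constant, and
$$
g(t)=-\sum_{\nu\ge\nu_0}\big(4^{-\nu}-|t-4^{1-\nu}|\big)_+ .
$$
Let $\Omega_0$ be defined by the inequalities
\begin{equation}\label{base}
\begin{gathered}
|\log|\omega||<1+\Re\sigma,\qquad|z|<1+\Re\sigma,\qquad|w_j|<1+2\Re\sigma\quad(1\le j\le N),\\
g(\Im\sigma)<\Re\sigma<\tfrac14 .
\end{gathered}
\end{equation}
It is bounded and pseudoconvex, since the last condition only restricts $\sigma$ to a planar domain. The set $\Omega_0\cap\{\Re\sigma<0\}$ is a disjoint union of open \emph{towers} $\cT_\nu$, $\nu\ge\nu_0$. On $\cT_\nu$ we have $|\Im\sigma-4d|<d+\Re\sigma$, where $d=4^{-\nu}$.

We modify each tower separately, using a parameter $\Lambda=\Lambda_\nu\ge\nu$. \emph{The number $\Lambda$ is chosen last, so large that the finitely many inequalities asserted for this $\nu$ hold.} Constants $C$ are independent of $\nu$ and $\Lambda$, while constants $C_\nu$ may depend on $\nu$ but not on $\Lambda$. The symbol $o(\cdot)$ refers to $\Lambda\to\infty$ with $\nu$ fixed. We usually omit the index $\nu$.

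Set $\eps=d/\nu$, $r=e^{-\Lambda/2}$, and
$$
\gamma(\zeta)=-\tfrac d2+4id+i\eps\zeta,\qquad\tw_j=w_j-\gamma(\zeta)/N,\qquad\ts=\sigma-\gamma(\zeta)=\sum_j\tw_j .
$$
A change of determination changes $\ts$ by a multiple of $2\pi i\eps$, so $\Re\ts$ is single valued. Next, let
$$
m=\lceil6\Theta^3\rceil,\quad K=\lceil4\pi\nu/\log\Theta\rceil,\quad\vt_k=\tfrac12(2m)^{k-K},\quad\Phi_k(x)=\Lambda e^{2\pi k(x+\nu)/K}
$$
for $0\le k\le K$. For $|x|\le\nu$ we have
\begin{equation}\label{levels}
\Lambda=\Phi_0\le\Phi_{k-1}\le\Phi_k\le\Theta\Phi_{k-1}.
\end{equation}
Put $\xi_{0,j}=e^\Lambda$. For $k\ge1$, let $\xi_{k,j}$ satisfy \eqref{xi1} and \eqref{xi2} with $\phi=\Phi_k$ and $\vt=\vt_0/4$. Define entire functions of $(\zeta,w)$ by
\begin{equation}\label{Ak}
F_k=\sum_{j=1}^N\xi_{k,j}(\zeta)\tw_j,\qquad A_0=1+F_0=1+e^\Lambda\ts,\qquad A_k=A_{k-1}^m+F_k .
\end{equation}
Let $\nabla$ be the gradient in the Euclidean coordinates $(\omega,w,z)$. For $\zeta\in R_\nu$ and $|w_j|\le2$,
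\begin{equation}\label{Fk}
|F_k|+|\nabla F_k|\le e^{\Theta\Phi_k(x)},\qquad|\nabla F_0|\le Ce^\Lambda .
\end{equation}

To define the fibers in the variable $z$, put
$$
\Phi=\Phi_K,\quad T=\Phi(0),\quad\delta=e^{-\pi\nu/4},\quad\Phi_*=T/\delta^2,\quad\tau(\zeta)=1+\delta-2\delta e^{\pi\zeta}.
$$
Since $\Phi(x)=Te^{2\pi x}$, we have
\begin{equation}\label{Phitau}
\Phi(x)=\tfrac14\Phi_*|1+\delta-\tau(\zeta)|^2 .
\end{equation}
Finally, let
\begin{gather*}
M=\Big\lfloor\frac{\lambda\Phi_*}{256\,\Theta}\Big\rfloor,\qquad L=\Big\lfloor\frac{(1-a)M}4\Big\rfloor,\\
b(\tau)=\tau^L-2^{-L},\qquad V(\zeta)=2\max\big(1,\ e\,|b(\tau(\zeta))|^{a/M}\big).
\end{gather*}
For fixed $\nu$, the numbers $T,\Phi_*,M,L$ are all comparable to $\Lambda$.

\emph{The domain $\Omega$ is obtained from $\Omega_0$ by removing, from each tower $\cT_\nu$, the points with $\Re\ts\le r$, except those that satisfy}
\begin{equation}\label{tooth}
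|\arg A_k|<\vt_k\quad(0\le k\le K),\qquad|z|V(\zeta)<\Re A_K
\end{equation}
\emph{for some determination $\zeta$.} The first conditions mean that $A_k$ lies in an open sector. We call the set of these exceptional points the \emph{tooth} of $\cT_\nu$.

At a point of the tooth, the condition on $A_0$ gives $\Re\ts>-r$ and $|\ts|<2r$. Hence the determination $\zeta$ is unique. The inequalities defining $\cT_\nu$ then give $|x|\le\nu/2+2$, $|y|<1$, $|w_j|<1$ and $|z|<1$.

\begin{lem}\label{elem}
Let $\zeta\in R_\nu$, $|w_j|\le2$ and $|z|\le2$.

{\bf (1)} The function $\log V$ is subharmonic and $V\le C_\nu$. We have $|\nabla V|\le C_\nu$ where $|\tau|\ge\frac34$, and $|\nabla V|\le C_\nu e^{\lambda\Phi(x)/(2\Theta)}$ almost everywhere.

{\bf (2)} If $|\ts|\ge r/3$, then $|A_K|\ge e^{\Lambda/3}$. If in addition $|\arg A_0|<\vt_0$, then all the conditions \eqref{tooth} hold.
\end{lem}

\begin{proof}
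{\bf (1)} The first two claims are clear, because $L\le M$. Where $|\tau|\ge\frac34$ we have $|b'/b|\le3L$, so $|\nabla V|\le C_\nu$. Where $|\tau|\le\frac34$ and $V>2$, we have $|b'|\le L$ and $|b|>e^{-M/a}$, so $|\nabla V|\le C_\nu e^{M/a}$. At such points \eqref{Phitau} gives $\Phi\ge\Phi_*/64$, and therefore $M/a\le2M\le\lambda\Phi/(2\Theta)$.

{\bf (2)} We have $|A_0|\ge e^{\Lambda/3}$. Suppose that $|A_{k-1}|\ge\exp(\Theta^{k-1}\Lambda/3)$. Then $|A_{k-1}|^m\ge\exp(2\Theta^{k+2}\Lambda)$, whereas $|F_k|\le\exp(\Theta^{k+1}\Lambda)$ by \eqref{levels} and \eqref{Fk}. Thus $|F_k|\le e^{-\Lambda}|A_{k-1}|^m$, and $|A_k|\ge\exp(\Theta^k\Lambda/3)$. If $|\arg A_{k-1}|<\vt_{k-1}$, it also follows that
$$
|\arg A_k|\le m\vt_{k-1}+2e^{-\Lambda}<\vt_k .
$$
In that case $\Re A_K\ge\frac12e^{\Lambda/3}>2V$.
\end{proof}

\subsection{Regularity of the boundary}

\begin{thm}\label{geom}
The set $\Omega$ is a bounded pseudoconvex domain with $C^\alpha$ boundary.
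\end{thm}

\begin{proof}
{\bf (1)} \emph{Pseudoconvexity.} Let $\Omega_\nu$ be the set obtained by modifying only the tower $\cT_\nu$. Let $\Omega_\nu'$ be the larger set obtained by imposing there only the condition on $A_0$. Both agree with $\Omega_0$ outside a compact set on which $\Re\sigma<0$ and $|\Im\sigma-4d|<d$.

In $\cT_\nu$, the set $\Omega_\nu'$ is defined by requiring $\ts$ to lie in a $2\pi i\eps$-periodic open subset of the plane. So it is open and locally pseudoconvex. By Lemma \ref{elem}(2), $\Omega_\nu$ coincides with $\Omega_\nu'$ where $\Re\ts>r/2$. Near a point where $\Re\ts<r$, at most one determination is relevant. There $\Omega_\nu$ is the intersection of $\Omega_0$ with the sets \eqref{tooth}, which are pseudoconvex because the $A_k$ are holomorphic and $|z|V$ is plurisubharmonic. Hence $\Omega_\nu$ is open and pseudoconvex.

Each point of $\Omega_0$ has a neighborhood that meets at most one tower. So $\Omega=\bigcap_\nu\Omega_\nu$ is open, and therefore pseudoconvex.

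\medskip
{\bf (2)} \emph{Reduction to a cusp condition.} The set $\Omega\cap\{\Re\sigma>0\}$ is convex in the coordinates $(\zeta,w,z)$. So the boundary is Lipschitz where $\Re\sigma>0$.

Let $Z_0\in b\Omega$ with $\Re\sigma(Z_0)\le0$. Choose $j$ such that $\omega(Z_0)$ is interior to $Q_j$, and let $v$ be the unit vector in the direction of $\Re w_j$. We show that, for some $t_0>0$ and all $Z\in\Omega$ near $Z_0$,
\begin{equation}\label{cusp}
Z+tv+Z'\in\Omega\qquad\text{whenever }0<t\le t_0,\ |Z'|\le t^\lambda .
\end{equation}
This suffices. Indeed, \eqref{cusp} implies that the reflected cusp at a point of the complement misses $\Omega$. Hence, near $Z_0$, each line parallel to $v$ crosses $b\Omega$ exactly once, and the height of the crossing is H\"older continuous of exponent $1/\lambda=\alpha$.

Consider the arc
$$
c(s)=Z+sv+(s/t)^\lambda Z',\quad0\le s\le t,\qquad\text{for which}\quad|c'(s)-v|\le\lambda s^{\lambda-1}.
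$$
In the direction $v$, each inequality in \eqref{base} other than $\Re\sigma<\frac14$ improves at a rate at least $1$. We can therefore choose $t_0$ and the neighborhood of $Z_0$, independently of the numbers $\Lambda_\nu$, with the following properties. The arc stays in $\Omega_0\cap\{\omega\in Q_j\}$, and $\Re\sigma$ and all the functions $\Re\ts$ increase along it at a rate at least $\frac12$.

It follows that the arc stays in $\Omega$ unless $Z$ is in a tooth. If $Z$ is in a tooth, then $\Re\ts>r$ for $s\ge5r$. So it remains to prove that \eqref{tooth} persists for $0\le s\le\min(t,5r)$. On this part of the arc $\zeta\in R_\nu$, and each $\Phi_k(x)$ varies by at most $C_\nu\Lambda r\le1$.

\medskip
{\bf (3)} \emph{The sectors.} We prove by induction on $k$ that, on the whole of this part of the arc,
\begin{equation}\label{mono}
\Big|\arg\frac{dA_k}{ds}\Big|<\vt_k,\qquad\Re\frac{dA_k}{ds}\ge\tfrac12e^{\Phi_k/\Theta}.
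\end{equation}
These inequalities imply that $A_k$ stays in its sector, and that $|A_k|\ge\frac s6e^{\Phi_k/\Theta}$.

Assume them for all indices less than $k$. Put $\Pi_l=\prod_{i=l}^{k-1}mA_i^{m-1}$, with $\Pi_k=1$. By \eqref{Ak},
$$
\p_{w_j}A_k=\sum_{l=0}^k\Pi_l\,\xi_{l,j},\qquad\nabla A_k=\sum_{l=0}^k\Pi_l\nabla F_l .
$$
By \eqref{xi2}, every term of the first sum has an argument of modulus at most
$$
(m-1)\sum_{i<k}\vt_i+\tfrac14\vt_0\le\tfrac34\vt_k .
$$
Let $\Sigma=\sum_l|\Pi_l\xi_{l,j}|$, so that $\Sigma\ge e^{\Phi_k/\Theta}$. Since $|c'-v|\le\lambda s^{\lambda-1}$, \eqref{mono} will follow if we show that
\begin{equation}\label{key}
s^{\lambda-1}|\Pi_l||\nabla F_l|=o(1)\,\Sigma,\qquad0\le l\le k .
\end{equation}

For $l=0$ this follows from \eqref{Fk}, since $s\le5r$. For $l\ge1$ put $E=e^{\Phi_{l-1}/\Theta}$. By \eqref{levels} and \eqref{Fk}, $|\nabla F_l|\le E^{\Theta^3}$. Keeping only the terms $l$ and $l-1$ of $\Sigma$, and using $|A_{l-1}|\ge sE/6$, we get
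$$
\Sigma\ge|\Pi_l|\,E\max(1,sE/6)^{m-1}\ge|\Pi_l|\,E\,(sE/6)^{\Theta^3-1}.
$$
Hence the left side of \eqref{key} is at most $Cs^{\lambda-\Theta^3}\Sigma$. As $\lambda>\Theta^3$ and $s\le5r$, this proves \eqref{key}.

\medskip
{\bf (4)} \emph{The fibers.} Evaluate $\Phi$ at the initial point of the arc. By \eqref{mono} and Lemma \ref{elem}(1),
$$
\frac d{ds}\Re A_K\ge\tfrac16e^{\Phi/\Theta},\qquad\Big|\frac d{ds}\big(|z|V\big)\Big|\le C_\nu e^{\lambda\Phi/(2\Theta)}s^{\lambda-1}.
$$
Let $s_1=6e^{-\Phi/\Theta}\sup_{R_\nu}V$. For $s\le s_1$ the second bound is at most $C_\nu e^{(1-\lambda/2)\Phi/\Theta}=o(e^{\Phi/\Theta})$, so $\Re A_K-|z|V$ increases. For $s\ge s_1$ we have $\Re A_K>\sup V\ge|z|V$. This proves \eqref{cusp}.

When $Z'=0$ the same argument applies at any point of $\Omega$ with $\Re\sigma\le0$, for as long as $\Re\sigma<\frac14$. So every such point is joined in $\Omega$ to the connected set $\Omega\cap\{\Re\sigma>0\}$. Thus $\Omega$ is connected.
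\end{proof}

\section{$L^p$-estimates for holomorphic functions}\label{sec3}

In this section we work in one tooth, with coordinates $(\zeta,\tw,z)$. The volume element in these coordinates is comparable to the Euclidean one. Let
$$
\Delta=\{\zeta:|y|<\tfrac12,\ |\tau(\zeta)|\le1\}.
$$
The function $\tau$ maps a neighborhood of $\Delta$ biholomorphically onto a neighborhood of the closed unit disc. We have $\tau(0)=1-\delta$, and $-1\le x\le\nu/4+1$ on $\Delta$.

Given $\zeta_1=x_1+iy_1\in\Delta$ and $0<\rho\le\Lambda^{-2}$, let $V_1$ be the supremum of $V$ on the disc $|\zeta-\zeta_1|<\rho$. Consider the polydisc
$$
\cP(\zeta_1,\rho)=\big\{|\zeta-\zeta_1|<\rho,\ \ |\tw_j|<e^{-2\Theta\Phi(x_1)},\ \ |z|<(1-\tfrac1M)/V_1\big\}.
$$
Its points satisfy \eqref{base} and lie in $\cT_\nu$. By \eqref{xi1} they satisfy $|F_k|\le e^{-\Lambda}$, so $|A_k-1|\le C_\nu e^{-\Lambda}$. Hence the polydisc lies in the tooth.

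For $h$ holomorphic on this polydisc, set
$$
h_M(\zeta)=\frac1{M!}\,\p_z^Mh(\zeta,0,0).
$$
We apply the mean value inequality in $(\zeta,\tw)$ and Cauchy's estimate in $z$, averaged over the radii between $(1-\frac2M)/V_1$ and $(1-\frac1M)/V_1$. For $q\ge2$ this gives
\begin{equation}\label{cauchy}
|h_M(\zeta_1)|\le e^{o(\Lambda)}\,V_1^M\rho^{-2/q}\,e^{4N\Theta\Phi(x_1)/q}\,\|h\|_{L^q(\cP(\zeta_1,\rho))}.
\end{equation}
If $|\tau(\zeta_1)|\ge\frac45$ and $\rho=\Lambda^{-2}$, then $V_1^M\le2V(\zeta_1)^M$ by Lemma \ref{elem}(1).

Put $b_0=b(1-\delta)$, so that $e^{-L/2}\le b_0\le e^{-\delta L}$ and $V(0)^M=(2e)^Mb_0^a$. For $h$ holomorphic on $\cP_0=\cP(0,\Lambda^{-2})$, define
$$
\cL(h)=\frac{h_M(0)}{(2e)^Mb_0^a}.
$$
By \eqref{cauchy},
\begin{equation}\label{L2}
|\cL(h)|\le e^{3N\Theta T}\|h\|_{L^2(\cP_0)}.
\end{equation}
For functions holomorphic on the whole tower, a far stronger bound holds in $L^p$.

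\begin{thm}\label{upper}
Let $\kappa=4N\Theta/p$. For every $h$ holomorphic on $\Omega\cap\cT_\nu$,
$$
|\cL(h)|\le\exp\big(-\kappa e^{\pi\nu/4}T\big)\,\|h\|_{L^p(\Omega\cap\cT_\nu)}.
$$
\end{thm}

\begin{proof}
Normalize the norm on the right to be $1$, and regard $h_M$ as a holomorphic function of $\tau$ on the closed unit disc. By \eqref{param} and the definitions of $M$ and $L$,
\begin{equation}\label{Lbig}
(1-a)L\ge\tfrac94\kappa\Phi_*,\qquad(1-a)M\ge4L .
\end{equation}

On the circle $|\tau|=1$ we have $\frac12\le|b|\le2$. So \eqref{cauchy} with $\rho=\Lambda^{-2}$ gives
\begin{equation}\label{circle}
|h_M|\le e^{o(\Lambda)}(2e)^Me^{\kappa\Phi}\qquad\text{for }|\tau|=1 .
\end{equation}

At a zero $\tau_i$ of $b$ we have $|\tau_i|=\frac12$, and $\Phi\le\Phi_*$ by \eqref{Phitau}. Take $\rho=\Lambda^{-2}e^{-M/a}$. On the corresponding disc $|b|\le C_\nu L\rho\le e^{-M/a}$, so $V_1=2$. Since $2/(ap)\le a$, \eqref{cauchy} yields
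$$
|h_M(\tau_i)|\le e^{o(\Lambda)}\,2^Me^{aM+\kappa\Phi_*}.
$$

Let $I(\tau)=\sum_{l<L}c_l(2\tau)^l$ be the polynomial that interpolates $h_M$ at the $L$ zeros of $b$. These zeros are equally spaced on a circle, so $|c_l|\le\max_i|h_M(\tau_i)|$. Using \eqref{Lbig}, on the closed unit disc we obtain
\begin{equation}\label{lagr}
|I|\le e^{o(\Lambda)}\,2^Me^{aM+\kappa\Phi_*+L}\le e^{o(\Lambda)}(2e)^Me^{-L}.
\end{equation}

The function $J=(h_M-I)/b$ is holomorphic on the closed disc, and it satisfies the bound \eqref{circle} on the circle. By \eqref{Phitau}, on the circle $\Phi$ agrees with the harmonic function
$$
\tfrac14\Phi_*\big[(1+\delta)^2+1-2(1+\delta)\Re\tau\big].
$$
Its value at $\tau=1-\delta$ is $\frac14\Phi_*(2\delta+3\delta^2)\le\delta\Phi_*$. Since $\log|J|$ is subharmonic,
$$
|J(1-\delta)|\le e^{o(\Lambda)}(2e)^Me^{\kappa\delta\Phi_*}.
$$

Now $h_M=I+bJ$. Combining the last estimate with \eqref{lagr} and \eqref{Lbig}, we find
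\begin{align*}
|\cL(h)|&\le e^{o(\Lambda)}\big(e^{-L}b_0^{-a}+b_0^{1-a}e^{\kappa\delta\Phi_*}\big)\\
&\le e^{o(\Lambda)}\big(e^{-L/2}+e^{-\frac54\kappa\delta\Phi_*}\big)\le e^{-\kappa\delta\Phi_*}.
\end{align*}
Finally, $\delta\Phi_*=e^{\pi\nu/4}T$.
\end{proof}

Almost holomorphic functions need not obey this bound. Put $Y=Y_\nu=\nu^3T$. The following lemma is proved in Section \ref{sec4}.

\begin{lem}\label{quasi}
There exist a function $G_\nu$ and a $(0,1)$-form $f_\nu$, both smooth on $\bbC^n$ and supported within distance $1$ of $\ov\Omega$, with the following properties.
\begin{itemize}
\item[{\bf (1)}] $f_\nu=\db G_\nu$ near $\ov\Omega$, and $G_\nu=0$ on $\Omega\setminus\cT_\nu$.
\item[{\bf (2)}] $\|G_\nu\|_{C^\nu(\bbC^n)}\le e^{3Y}$ and $\|f_\nu\|_{C^\nu(\bbC^n)}\le e^{-Y}$.
\item[{\bf (3)}] $G_\nu$ is holomorphic on $\cP_0$, and $\cL(G_\nu)\ge1/e$.
\end{itemize}
\end{lem}

\begin{cor}\label{noapprox}
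If $\nu$ is large, no holomorphic function $h$ on $\Omega$ satisfies both
$$
\|h-G_\nu\|_{L^2(\Omega\cap\cT_\nu)}\le e^{-Y/3}\qquad\text{and}\qquad\|h\|_{L^p(\Omega\cap\cT_\nu)}\le e^{4Y}.
$$
\end{cor}

\begin{proof}
By \eqref{L2} and Theorem \ref{upper}, such a function would satisfy
$$
e^{-1}-\exp\big((3N\Theta-\nu^3/3)T\big)\le|\cL(h)|\le\exp\big((4\nu^3-\kappa e^{\pi\nu/4})T\big).
$$
Since $T\ge\nu$, this is false for large $\nu$.
\end{proof}

\section{Proofs of the main results and of Lemmas \ref{cover} and \ref{quasi}}\label{sec4}

\subsection{Proof of Theorem \ref{main1}}
The domain has the required properties by Theorem \ref{geom}. Put
$$
f=\sum_\nu e^{Y_\nu/2}f_\nu,\qquad G=\sum_\nu e^{Y_\nu/2}G_\nu .
$$
By Lemma \ref{quasi}(2), the first series converges in $C^\infty(\bbC^n)$. On $\Omega$ its partial sums belong to $\db\,C^\infty(\ov\Omega)$. The second series is locally finite in $\Omega$, and $\db G=f$ there.

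Suppose that $u\in L^p(\Omega)$ and $\db u=f$. Then $h=e^{-Y_\nu/2}(G-u)$ is holomorphic in $\Omega$, and it equals $G_\nu-e^{-Y_\nu/2}u$ on $\Omega\cap\cT_\nu$. For large $\nu$ this contradicts Corollary \ref{noapprox}. \qed

\subsection{Proof of Theorem \ref{main2}}
Suppose that $P$ maps $C^\infty(\ov\Omega)$ into $L^p(\Omega)$. Since $P$ is continuous on $L^2$, the closed graph theorem gives an integer $k$ such that
$$
\|Pg\|_{L^p(\Omega)}\le C\|g\|_{C^k(\bbC^n)},\qquad g\in C_c^\infty(\bbC^n).
$$
So $h=PG_\nu$ satisfies $\|h\|_{L^p}\le Ce^{3Y}$ for $\nu\ge k$.

By H\"ormander's theorem there is $u$ with $\db u=f_\nu$ on $\Omega$ and $\|u\|_{L^2}\le Ce^{-Y}$. Then $G_\nu-u\in A^2(\Omega)$, and so $h-G_\nu=Pu-u$. Thus $\|h-G_\nu\|_{L^2}\le Ce^{-Y}$, which contradicts Corollary \ref{noapprox}. \qed

\subsection{Proof of Corollary \ref{main3}}
Part (1) follows from case (I), since $W^s(\bbC^4)\subset L^p(\bbC^4)$ for some $p>2$.

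For (2), take the domain of case (I) with $p=8/3$. Let $B$ be a ball that contains the $2$-neighborhood of $\ov\Omega$, and let $\cU=B\setminus\ov\Omega$. Suppose that $\db:L^2_{0,2}(\cU)\to L^2_{0,3}(\cU)$ has closed range. Then so has its adjoint. By the Hodge star, this adjoint is the closure of $\db$ acting on compactly supported smooth $(0,1)$-forms on $\cU$; see \cite[Lemma 6.1]{CH}.

The form $f_\nu-\db G_\nu$ has compact support in $\cU$, and its $\db$ is $\db f_\nu$. Hence there is an $L^2$ form $\psi$, vanishing outside $\cU$, with
$$
\db\psi=\db f_\nu\ \text{ on }\bbC^4,\qquad\|\psi\|_{L^2}\le C\|\db f_\nu\|_{L^2}\le Ce^{-Y}.
$$
The form $f_\nu-\psi$ is closed and compactly supported. Convolution with the Bochner--Martinelli kernel gives a primitive $u$ of it with $\|u\|_{W^1(B)}\le Ce^{-Y}$. By Sobolev's inequality, $\|u\|_{L^{8/3}(\Omega)}\le Ce^{-Y}$. Since $\psi=0$ on $\Omega$, the function $h=G_\nu-u$ is holomorphic there. This contradicts Corollary \ref{noapprox}. \qed

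\subsection{Proof of Lemma \ref{cover}}
Let $\eta>0$. We call a compact set $Q$ \emph{$\eta$-good} if there are a holomorphic determination $\zeta_Q$ of $-i\log\omega$ near $Q$, a real number $x_Q$, and polynomials $P_S$ defined for all large real $S$, such that
\begin{itemize}
\item $|\Re\zeta_Q-x_Q|\le\eta$ on $Q$;
\item $P_S\,e^{S(\zeta_Q-x_Q)}\to1$ uniformly on $Q$ as $S\to\infty$;
\item $|P_S|\le e^{\eta S}$ on the disc $|\omega|\le e^3$.
\end{itemize}

We first show that a cover by $\eta$-good sets is $\Theta$-admissible whenever $\Theta>e^{2\pi\eta}$. Let $Q$ be one of the sets. Put $x_l=x_Q+2\pi l$ and $S_l=\phi'(x_l)$, and define
$$
\xi(\zeta)=\sum_{l\in\bbZ:\ |x_l|\le\nu+\eta}e^{\phi(x_l)+S_l(\zeta-x_l)}P_{S_l}(e^{i\zeta}).
$$
All the $S_l$ tend to $+\infty$ with $\Lambda$. For $|y|\le3$, by the convexity of $\phi$, each term has modulus at most
$$
e^{\phi(x_l)+S_l(x+\eta-x_l)}\le e^{\phi(x+\eta)}\le\exp\big(e^{2\pi\eta}\phi(x)\big).
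$$
Together with Cauchy's estimate on discs of radius $1/\Lambda$, this gives \eqref{xi1}.

If $\zeta\in R_\nu$ and $\omega=e^{i\zeta}\in Q$, then $\zeta=\zeta_Q(\omega)+2\pi l'$ for an index $l'$ with $|x-x_{l'}|\le\eta$. The $l$-th term is then
$$
e^{\phi(x_l)+S_l(x_{l'}-x_l)}\,(1+o(1)).
$$
Hence $\arg\xi=o(1)$, and the term $l=l'$ gives $|\xi|\ge\frac12\exp(e^{-2\pi\eta}\phi(x))$. This proves \eqref{xi2}.

It remains to find good sets. We must approximate $g_S=e^{-S(\zeta_Q-x_Q)}$ by polynomials.

{\bf (1)} Take the two sets $Q=\{|\log|\omega||\le2,\ |\arg(\pm\omega)|\le2\pi/3\}$. Each has connected complement. Fix a neighborhood $Q'$ of $Q$ on which $\zeta_Q$ is defined and bounded. By the Bernstein--Walsh theorem \cite[Chapters 5 and 6]{Ran}, there are $\theta<1$ and $C$ with the following property. Every bounded holomorphic function $g$ on $Q'$ is approximated on $Q$, within $C\theta^D\sup_{Q'}|g|$, by a polynomial of degree $D$. Moreover, a polynomial of degree $D$ is bounded on $|\omega|\le e^3$ by $C^D$ times its supremum on $Q$.

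We have $|g_S|^{\pm1}\le e^{CS}$ on $Q'$. Taking $D=\lceil C'S\rceil$ with $C'$ large, we see that $Q$ is $\eta$-good for some $\eta$.

{\bf (2)} Let $|\log|\omega_0||\le1$ and $0<\rho\le\frac12$. Take
$$
Q=\{|\omega/\omega_0-1|\le e^{-5}\rho\},\qquad x_Q=\Re\zeta_Q(\omega_0).
$$
For $|\omega/\omega_0-1|\le\rho$ we have $|g_S|^{\pm1}\le e^{2\rho S}$. Let $P_S$ be the Taylor polynomial of $g_S$ at $\omega_0$, of degree $D=\lceil\rho S\rceil$. Cauchy's estimates give
$$
|P_S/g_S-1|\le2e^{-\rho S}\ \text{ on }Q,\qquad|P_S|\le(D+1)e^{2\rho S}(60/\rho)^D\ \text{ for }|\omega|\le e^3 .
$$
So $Q$ is $\eta$-good with $\eta=3\rho+\rho\log(60/\rho)$, which tends to $0$ with $\rho$. The interiors of finitely many such discs cover $\{|\log|\omega||\le1\}$. \qed

\subsection{Proof of Lemma \ref{quasi}}
We work on the open set where $|x|<4$, $|y|<2$, $|w_j|<2$, $|z|<2$ and $|\ts|<2r$. There $\zeta$ is a single-valued holomorphic function. If $\nu_0$ is large, then $|\tau-1|\le\frac14$ on this set. Hence $b(\tau)^a$ has a holomorphic determination which is positive at $\zeta=0$. Put
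$$
H=\Big(\frac{2ez}{A_K+1/M}\Big)^Mb(\tau)^a\,e^{-Y\zeta^2}.
$$
By the definition of $V$,
\begin{equation}\label{H}
|H|\le\Big(\frac{|z|V}{|A_K+1/M|}\Big)^Me^{Y(y^2-x^2)}.
\end{equation}
Since $A_K=1$ where $\tw=0$, we have $\cL(H)=(1+1/M)^{-M}\ge1/e$.

Let $\chi=\chi_1(x)\chi_2(\ts/r)$, where $\chi_1$ and $\chi_2$ are fixed smooth cutoffs. We take $\chi_1=1$ on $[-2,2]$ with support in $[-3,3]$, and $\chi_2=1$ on the disc of radius $\frac12$ with compact support in the open unit disc. The set $\cK=\ov\Omega\cap\supp\chi$ is compact, and its points are limits of points of the tooth. So on $\cK$ we have $|y|\le1$ and $|z|V\le\Re A_K$. Consequently, on $\cK$,
\begin{equation}\label{onK}
|z|V\le|A_K+1/M|,\qquad1+|A_K|\le2M|A_K+1/M| .
\end{equation}

We need to control $H$ in a neighborhood of $\cK$. By \eqref{Fk}, $|F_k|+|\nabla F_k|\le E:=\exp(\Theta e^{8\pi}T)$ for $|x|\le4$. If $|\nabla A_{k-1}|\le\Gamma(1+|A_{k-1}|)$ with $\Gamma\ge1$, then \eqref{Ak} gives
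$$
|\nabla A_k|\le2m\Gamma(1+|A_{k-1}|^m)+E\le5mE\,\Gamma(1+|A_k|).
$$
Since $K\le C\nu$, it follows that
$$
|\nabla A_K|\le e^{C_1\nu T}(1+|A_K|),
$$
with $C_1\ge1$ independent of $\nu$.

Let $\rho=e^{-2C_1\nu T}$, and consider a ball of radius $\rho$ centered in $\cK$. On it, by \eqref{onK}, $A_K+1/M$ differs from its value at the center by a relative error at most $1/M$. By Lemma \ref{elem}(1), $|z|V$ varies by at most $M^{-2}$. So, on the $\rho$-neighborhood of $\cK$, the function $H$ is holomorphic and
$$
|H|\le10\,e^{Y(y^2-x^2)}\le e^{2Y}.
$$
At the points of this neighborhood that are within distance $\rho$ of $\supp d\chi$, we claim that $|H|\le e^{-2Y}$. Indeed, at such a point either $|x|\ge2-C\rho$, and the last display applies, or $|\ts|\ge r/3$. In the second case \eqref{H} and Lemma \ref{elem}(2) give
$$
|H|\le(C_\nu e^{-\Lambda/3})^Me^{2Y}\le e^{-2Y}.
$$

Choose a cutoff $\chi_3$ that equals $1$ near $\cK$, is supported in the $\rho/2$-neighborhood of $\cK$, and satisfies $|\nabla^k\chi_3|\le C_k\rho^{-k}$. Set
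$$
G_\nu=\chi_3\,\chi\,H,\qquad f_\nu=\chi_3\,H\,\db\chi .
$$
The difference $\db G_\nu-f_\nu=\chi H\,\db\chi_3$ has compact support disjoint from $\ov\Omega$, which gives (1). On $\cP_0$ we have $G_\nu=H$, which gives (3). Finally, Cauchy's estimates for $H$ show that
$$
\|G_\nu\|_{C^\nu}\le C_\nu\rho^{-\nu-1}e^{2Y},\qquad\|f_\nu\|_{C^\nu}\le C_\nu\rho^{-\nu-1}e^{-2Y}.
$$
If $\nu_0\ge8C_1$, then $\rho^{-\nu-1}\le e^{Y/2}$, and (2) follows. \qed

\subsection{Local solvability}\label{local}
We end by justifying the claim that the obstruction is global. The argument is Dufresnoy's \cite{Duf}, and it is not used above.

Let $\Omega$ be any bounded pseudoconvex domain with $C^\alpha$ boundary, and let $f$ be a smooth $(0,1)$-form on $\bbC^n$ that is closed on $\Omega$. Let $U'\Subset U$ be small balls about a boundary point, and let $v$ be the inward direction of the graph there. For $k\ge k_0$ the pseudoconvex open sets $D_k=(\Omega-2^{-k}v)\cap U$ decrease. They lie within distance $2^{-k}$ of $\Omega$, and they contain the $c2^{-k/\alpha}$-neighborhood of $\ov\Omega\cap U'$.

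The form $\db f$ vanishes to infinite order on $\ov\Omega$. So the $L^2$-minimal solution of $\db g_k=\db f$ on $D_k$ has norm $O(2^{-jk})$ for every $j$. By H\"ormander's theorem, solve $\db u_*=f-g_{k_0}$ on $D_{k_0}$ and $\db u_k=g_k-g_{k+1}$ on $D_{k+1}$. Interior elliptic estimates for $g_k$ and $u_k$ cost only powers of $2^k$. Hence $u_*+\sum_{k\ge k_0}u_k$ converges with all its derivatives on $\ov\Omega\cap U'$, and its sum is a primitive of $f$.

\begin{thebibliography}{99}

\bibitem{Barrett} D. E. Barrett, Behavior of the Bergman projection on the Diederich--Forn\ae ss worm, \emph{Acta Math.} 168 (1992), 1--10.

\bibitem{BEP} D. E. Barrett, D. Ehsani and M. M. Peloso, Regularity of projection operators attached to worm domains, \emph{Doc. Math.} 20 (2015), 1207--1225.

\bibitem{CH} D. Chakrabarti and P. S. Harrington, A modified Morrey--Kohn--H\"ormander identity and applications, arXiv:1811.03715.

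\bibitem{CC} J. Chaumat and A.-M. Chollet, R\'egularit\'e h\"old\'erienne de l'op\'erateur $\db$ sur le triangle de Hartogs, \emph{Ann. Inst. Fourier} 41 (1991), 867--882.

\bibitem{Chen} B.-Y. Chen, Every bounded pseudoconvex domain with H\"older boundary is hyperconvex, \emph{Bull. London Math. Soc.} 53 (2021), 1009--1015.

\bibitem{Christ} M. Christ, Global $C^\infty$ irregularity of the $\db$-Neumann problem for worm domains, \emph{J. Amer. Math. Soc.} 9 (1996), 1171--1185.

\bibitem{CL} G. C\oe ur\'e and J.-J. Loeb, A counterexample to the Serre problem with a bounded domain of $\bbC^2$ as fiber, \emph{Ann. of Math.} 122 (1985), 329--334.

\bibitem{DF} K. Diederich and J. E. Forn\ae ss, Pseudoconvex domains: an example with nontrivial Nebenh\"ulle, \emph{Math. Ann.} 225 (1977), 275--292.

\bibitem{Duf} A. Dufresnoy, Sur l'op\'erateur $d''$ et les fonctions diff\'erentiables au sens de Whitney, \emph{Ann. Inst. Fourier} 29 (1979), 229--238.

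\bibitem{FS} J. E. Forn\ae ss and N. Sibony, Smooth pseudoconvex domains in $\bbC^2$ for which the corona theorem and $L^p$ estimates for $\db$ fail, in \emph{Complex Analysis and Geometry}, Plenum, 1993, 209--222.

\bibitem{FLS} S. Fu, C. Laurent-Thi\'ebaut and M.-C. Shaw, Hearing pseudoconvexity in Lipschitz domains with holes via $\db$, \emph{Math. Z.} 287 (2017), 1157--1181; arXiv:1609.07454.

\bibitem{Har} P. S. Harrington, Sobolev estimates for the Cauchy--Riemann complex on $C^1$ pseudoconvex domains, \emph{Math. Z.} 262 (2009), 199--217.

\bibitem{Hor} L. H\"ormander, $L^2$ estimates and existence theorems for the $\db$ operator, \emph{Acta Math.} 113 (1965), 89--152.

\bibitem{Kohn} J. J. Kohn, Global regularity for $\db$ on weakly pseudo-convex manifolds, \emph{Trans. Amer. Math. Soc.} 181 (1973), 273--292.

\bibitem{LS} L. Lanzani and E. M. Stein, On regularity and irregularity of certain holomorphic singular integral operators, arXiv:1901.03402.

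\bibitem{MS} J. Michel and M.-C. Shaw, The $\db$ problem on domains with piecewise smooth boundaries with applications, \emph{Trans. Amer. Math. Soc.} 351 (1999), 4365--4380.

\bibitem{MP} A. Monguzzi and M. M. Peloso, Regularity of the Szeg\"o projection on model worm domains, \emph{Complex Var. Elliptic Equ.} 62 (2017), 1287--1307; arXiv:1602.02615.

\bibitem{Ran} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{Shaw} M.-C. Shaw, $L^2$-Sobolev theory for $\db$ on domains in $\mathbb{CP}^n$, arXiv:2507.19355.

\bibitem{Sib1} N. Sibony, Prolongement des fonctions holomorphes born\'ees et m\'etrique de Carath\'eodory, \emph{Invent. Math.} 29 (1975), 205--230.

\bibitem{Sib2} N. Sibony, Un exemple de domaine pseudoconvexe r\'egulier o\`u l'\'equation $\db u=f$ n'admet pas de solution born\'ee pour $f$ born\'ee, \emph{Invent. Math.} 62 (1980), 235--242.

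\bibitem{Skoda} H. Skoda, Fibr\'es holomorphes \`a base et \`a fibre de Stein, \emph{Invent. Math.} 43 (1977), 97--107.

\end{thebibliography}

\end{document}
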